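\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{First-order phase transition for the Falicov--Kimball and asymmetric Hubbard models away from half-filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

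\begin{abstract}
We prove that the Falicov--Kimball model on $\Z^d$, $d\ge2$, has a first-order phase transition at all small temperatures when the repulsion is strong and the band of light particles is partially filled. This settles a conjecture of Freericks, Lieb and Ueltschi. One phase is almost full of heavy particles and the other is close to a Fermi sea. The transition survives every weak finite range perturbation. In particular it occurs in the Hubbard model with very unequal hoppings, for which we obtain segregation at positive temperature at all densities away from half-filling. We also obtain spontaneous magnetisation for a doped Kondo lattice with strong easy-axis anisotropy. The proof carries the Pirogov--Sina\"i--Zahradn\'ik approach to saturated interactions over to gapless quantum phases, with a gluing construction in place of the cluster expansion.
\end{abstract}

\noindent{\small\textbf{\textit{Keywords---}} Hubbard model, Falicov--Kimball model, segregation, saturated interaction, Peierls condition, Pirogov--Sina\"i--Zahradn\'ik theory}

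\section{Introduction}

Fermions that hop on a lattice and interact on each site are used to model magnetism, valence changes and metal-insulator transitions in solids, as well as mixtures of cold atoms. The best known example is the Hubbard model. In its asymmetric version the two species of particles have different hopping amplitudes. When one amplitude vanishes we get the Falicov--Kimball model \cite{FK}, which was introduced to explain discontinuous transitions between a semiconductor and a metal. In the Kondo lattice the heavy particles are replaced by localised spins.

The equilibrium of such a system at temperature $T$ is described by its Gibbs states and its pressure. A first-order phase transition occurs when the pressure is not differentiable in a chemical potential or a field. Two phases with different densities then coexist, and a system prepared at an intermediate density splits into macroscopic regions occupied by each of them.

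The known proofs of phase transitions for these models concern insulating phases. At half-filling, Kennedy and Lieb \cite{KL} established chessboard order for the Falicov--Kimball model at low temperature. Quantum versions of the Pirogov--Sina\"i--Zahradn\'ik (PSZ) theory \cite{PS,Z} were developed in \cite{BKU,DFF,KU} and apply to many periodic phases at strong coupling. They expand around classical ground states with an energy gap. A partially filled band has no gap and is not close to any classical configuration, so it lies outside their scope.

Away from half-filling, Freericks and Falicov \cite{FF} predicted that the heavy particles gather in one region and leave the rest of the space to the light ones. This segregation was proved for ground states by Lemberger \cite{Lem} in dimension one and by Freericks, Lieb and Ueltschi \cite{FLU} in every dimension; see also \cite{Gold}. Ueltschi \cite{U} extended it to the ground states of the asymmetric Hubbard model. At positive temperature the bounds of \cite{FLU} show that interfaces become rare as $T\to0$. This holds in dimension one as well, and it does not imply a phase transition. Freericks, Lieb and Ueltschi conjectured that for $d\ge2$ a first-order transition in the chemical potentials takes place at low temperature. To our knowledge the conjecture has remained open, even for immobile heavy particles.

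We prove it here, for the Falicov--Kimball model and for all its weak finite range perturbations, uniformly down to $T=0$. The perturbation may let the heavy particles hop, hybridise the two species, or make the light particles interact. In the last case the low temperature behaviour of the Fermi sea is itself unknown, and the proof does not need to know it. The same argument gives ferromagnetism at positive temperature for an anisotropic Kondo lattice, by the double exchange mechanism of Zener \cite{Zen}. The rigorous results we know on ferromagnetism with partially filled bands, such as \cite{TT}, concern ground states.

Our starting point is the \emph{saturation property}, through which Dereudre and Renaud-Chan \cite{DR1,DR2} proved liquid-gas transitions for Gibbs point processes. They apply the PSZ theory to two homogeneous ensembles, one empty and one dense, in which the energy is explicit. Their Peierls condition comes from the vacant space wasted along an interface. The Falicov--Kimball interaction has this structure. Where heavy particles are absent, or present everywhere, the light particles are free. Along an interface their wave functions must vanish, and this wastes kinetic energy.

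In \cite{DR1} saturation makes the weights of contours factorise, which leads to a cluster expansion. This step fails for a Fermi sea. We use saturation in another way: two states which are close to the same saturated ensemble can be glued together at a cost much smaller than that of an interface. Zahradn\'ik's induction on the size of contours can then be run on the variational principle alone. Coexistence without a description of the phases has been obtained before by reflection positivity \cite{KS,HJLP}, which we do not assume. Among the tools that we borrow are the Berezin--Li--Yau inequality \cite{Ber,LY}, the IMS formula, localisation in Fock space \cite{DG,HLS} and Shearer's inequality \cite{CGFS}.

Section \ref{S2} defines the models and their equilibrium states. The results are stated in Section \ref{S3} and proved in Section \ref{S4}. Annex A collects standard inequalities, and Annex B is devoted to the gluing construction behind Proposition \ref{P:glue}.

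\section{Lattice fermions with saturated interaction}\label{S2}

\subsection{State spaces and notations}

Let $d\ge2$ and $\T=(\Z/L\Z)^d$. Sums over $xy$ run over unordered pairs of nearest neighbours, called edges. Distances are taken in the supremum norm. For a function $g$ on $\T$ we write $\nabla_{xy}g=g(x)-g(y)$ and $\Delta g(x)=\sum_{y\sim x}(g(y)-g(x))$.

Each site $x$ carries a two-level system with a distinguished projection $w_x$. It is either a heavy fermion mode, with $w_x=f_x^*f_x$, or a spin $\frac12$, with $w_x=S^z_x+\frac12$. The $w_x$ commute, so in any state $w=(w_x)$ is a random element of $\{0,1\}^\T$. We put $P_{x,1}=w_x$ and $P_{x,0}=1-w_x$.

Each site also carries light fermion modes $c_{x,a}$, $a\in\A$, where the set of species is $\A=\{0\}$ or $\A=\{0,1\}$. We set
\[
n_{x,a}=c_{x,a}^*c_{x,a},\qquad h_{xy,a}=c_{x,a}^*c_{y,a}+c_{y,a}^*c_{x,a},\qquad m_{x,a}=n_{x,a}(1-P_{x,a}),
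\]
and $m_x=\sum_{a\in\A}m_{x,a}$. The projection $m_{x,a}$ detects a particle of species $a$ on a site where $w_x\ne a$. We call such a particle \emph{misplaced}.

An operator is even if it commutes with the parity of the total number of fermions. A \emph{state} is an even density matrix $\varrho$. We write $\av{\cdot}_\varrho$ for its expectation, $\varrho|_X$ for its restriction to the sites of $X$, and $S(\varrho)=-\Tr\varrho\ln\varrho$. The symbol $\#$ stands for $0$ or $1$.

\subsection{Interaction}

Let $\mu\in(-2d,2d)$ and $A(k)=-2\sum_i\cos k_i-\mu$. We also denote by $A$ the operator on $\ell^2(\T)$ with this symbol, and by $A_\pm\ge0$ its positive and negative parts. With $dk$ the uniform probability measure on $[-\pi,\pi]^d$, the density and the pressure of the Fermi sea are
\[
\rho_F(\mu)=\int\one_{\{A(k)<0\}}\,dk,\qquad p_F(\mu)=\int A_-(k)\,dk .
\]

\begin{definition}
Let $U>0$ and $r\ge1$. Let $V_0$ be an even self-adjoint operator supported in $[-r,r]^d$, with translates $V_x$. For $\nu\in\mathbb R$ the Hamiltonian is
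\[
H_\nu=H^0+\sum_xV_x-\nu\sum_xw_x,
\]
where
\[
H^0=\sum_{a\in\A}\Big(-\sum_{xy}h_{xy,a}-\mu\sum_xn_{x,a}+p_F\sum_xP_{x,a}\Big)+U\sum_xm_x .
\]
\end{definition}

Suppose that $w\equiv\#$ and that no particle is misplaced. Then the interaction vanishes, whatever the light particles do, and they form a free Fermi gas (an empty one if $\#\notin\A$). This is the saturation property in our setting. The term $p_F$ only shifts $\nu$; it gives both ensembles the ground state energy density $0$.

The \emph{asymmetric Hubbard model}, with chemical potentials $\mu$ and $\mu_f$, is
\begin{equation}\label{hub}
-\sum_{xy}(c_x^*c_y+c_y^*c_x)-t\sum_{xy}(f_x^*f_y+f_y^*f_x)+U\sum_xn_xw_x-\mu\sum_xn_x-\mu_f\sum_xw_x .
\end{equation}
Up to a constant it equals $H_\nu$ with $\A=\{0\}$, $\nu=\mu_f-p_F$ and $\|V_0\|\le d|t|$. The case $t=0$ is the \emph{Falicov--Kimball model}.

The \emph{anisotropic Kondo lattice} has $\A=\{0,1\}$, where $1$ means spin up. At chemical potential $\mu'$ and in a field $\nu$ it is
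\begin{multline}\label{kondo}
-\sum_{xy,a}h_{xy,a}-\mu'\sum_{x,a}n_{x,a}-J_z\sum_xS_x^z(n_{x,1}-n_{x,0})\\
-J_\perp\sum_x(S_x^+c_{x,0}^*c_{x,1}+S_x^-c_{x,1}^*c_{x,0})-\nu\sum_xS^z_x .
\end{multline}
Up to a constant it equals $H_\nu$ with $U=J_z$, $\mu=\mu'+J_z/2$ and $\|V_0\|=|J_\perp|$.

\subsection{Gibbs states}

At temperature $T\ge0$ the free energy of a state and the pressure are
\[
\F_\nu(\varrho)=\av{H_\nu}_\varrho-TS(\varrho),\qquad \psi_L(\nu)=-L^{-d}\min_\varrho\F_\nu(\varrho).
\]
For $T>0$ the minimiser is the Gibbs state, proportional to $e^{-H_\nu/T}$, and $\psi_L'(\nu)$ is the mean of $w_0$ in this state. As $L\to\infty$, $\psi_L$ converges to a convex function $\psi$ \cite{AM,Ru}. We write $\psi'(\nu-)$ and $\psi'(\nu+)$ for its one-sided derivatives.

\begin{definition}
An \emph{equilibrium sequence} at $\nu$ is a sequence of translation invariant states $\varrho_L$, on tori whose sides tend to infinity, such that $L^{-d}\F_\nu(\varrho_L)\to-\psi(\nu)$.
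\end{definition}

Gibbs states with parameters $\nu_L\to\nu$ are an example; for $T>0$ their limit points are translation invariant KMS states. For every equilibrium sequence, the inequality $\F_{\nu'}\ge-L^d\psi_L(\nu')$ shows that the limit points of $\av{w_0}_{\varrho_L}$ lie in $[\psi'(\nu-),\psi'(\nu+)]$.

\section{Results}\label{S3}

Our first result is the conjectured transition. It includes the case $t=0$.

\begin{theorem}\label{T:hub}
Let $d\ge2$, $\mu\in(-2d,2d)$ and $\kappa\in(0,\frac12)$. There is $\eps>0$ such that, if $U\ge1/\eps$, $|t|\le\eps$ and $0\le T\le\eps$, the pressure of the model \eqref{hub} is not differentiable in $\mu_f$ at some point $\mu_f^c$ with $|\mu_f^c-p_F(\mu)|\le\kappa$. At this point there are two equilibrium sequences with the following densities.
\begin{itemize}
\item In the first, the heavy density is at most $\kappa$ and the light density is within $\kappa$ of $\rho_F(\mu)$.
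\item In the second, the heavy density is at least $1-\kappa$ and the light density is at most $\kappa$.
\end{itemize}
\end{theorem}

When the numbers of particles are fixed, no parameter has to be tuned.

\begin{theorem}\label{T:seg}
Let $d\ge2$, $\kappa>0$ and $\rho_c,\rho_f\in(0,1)$ with $\rho_c+\rho_f\ne1$. There is $\eps>0$ such that the following holds if $U\ge1/\eps$, $|t|\le\eps$ and $0\le T\le\eps$. In the canonical Gibbs states of \eqref{hub} on tori of even side, with light and heavy densities tending to $\rho_c$ and $\rho_f$,
\[
\sup_{y\in\Z^d}\ \limsup_{L\to\infty}\ \av{|w_0-w_y|}\le\kappa .
\]
\end{theorem}

At $T=0$ the canonical state is the uniform mixture of the ground states. In a homogeneous phase with decaying correlations, $\av{|w_0-w_y|}$ would tend to $2\rho_f(1-\rho_f)$ as $y\to\infty$. The theorem therefore expresses long range order. Its point is that the temperature is fixed before $y$ is sent to infinity.

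\begin{theorem}\label{T:kondo}
Let $d\ge2$, $\mu\in(-2d,2d)$ and $\kappa\in(0,\frac12)$. There is $\eps>0$ such that, if $J_z\ge1/\eps$, $|J_\perp|\le\eps$ and $0\le T\le\eps$, the model \eqref{kondo} with $\mu'=\mu-J_z/2$ has in zero field an equilibrium sequence with $\av{S^z_0}\ge\frac12-\kappa$. In this sequence the density of up electrons is within $\kappa$ of $\rho_F(\mu)$, and that of down electrons is at most $\kappa$.
\end{theorem}

The three theorems follow from one statement, in which the perturbation is arbitrary. We denote by $\widehat n_a(k)$ the number operator of species $a$ in the plane wave of momentum $k\in\frac{2\pi}L\T$.

\begin{proposition}\label{P:main}
Let $d\ge2$, $r\ge1$, $0<\mu^*<2d$ and $\kappa\in(0,\frac12)$. There is $\eps>0$ such that, whenever
\begin{equation}\label{small}
|\mu|\le\mu^*,\qquad U\ge1/\eps,\qquad\|V_0\|\le\eps,\qquad0\le T\le\eps,
\end{equation}
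the following statements hold.
\begin{enumerate}
\item There is a unique $\nu_c$ with $\psi'(\nu_c-)\le\kappa$ and $\psi'(\nu_c+)\ge1-\kappa$. It satisfies $|\nu_c|\le\kappa$.
\item For each $\#$ there is an equilibrium sequence at $\nu_c$ in which $\av{P_{0,\#}}\ge1-\kappa$ and
\[
L^{-d}\sum_k\big|\av{\widehat n_a(k)}-\one_{\{a=\#,\ A(k)<0\}}\big|\le\kappa/2\qquad(a\in\A).
\]
\item Every equilibrium sequence, at any $\nu$, satisfies $\limsup_L\av{|w_0-w_y|}\le\kappa$ for all $y\in\Z^d$.
\end{enumerate}
\end{proposition}

\begin{remark}
We have not tried to optimise $\eps$, and the method reaches neither the symmetric Hubbard model $t=1$ nor the isotropic Kondo lattice. We make no claim about transport, or about the decay of correlations inside a phase. For a general $V_0$ each of the two phases may split further, for instance by becoming superconducting.
\end{remark}

\section{Proof}\label{S4}

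Here is the plan. In Sections \ref{s1} and \ref{s2} we localise the energy and show that each edge on which $w$ changes has a positive cost. In Section \ref{s3} we define contours and erase those below a given size. What remains, the skeleton, divides the torus into regions labelled $0$ and $1$.

In Section \ref{s4} we introduce the parameters $\nu_0\le\nu_1$ at which the mean of $w_0$ equals $\eta$ and $1-\eta$, for a small $\eta$. The Gibbs states at these parameters serve as boundary conditions. Gluing them around the regions of a skeleton shows that the skeleton costs a free energy proportional to its size. In Section \ref{s5} we deduce by induction that large contours are rare and that $\nu_1-\nu_0\to0$ as $L\to\infty$. The density thus jumps in the limit, and we conclude in Sections \ref{s6} and \ref{s7}.

Throughout we assume \eqref{small}, with $\eps\le1$, and $L\ge1/\eps$. The positive constants $c,C,\alpha$ depend only on $d,r,\mu^*$. If $T=0$, we use the temperature $1/L$ on the torus of side $L$. This changes $\F_\nu$ by at most $L^{d-1}\ln8$, so it affects neither $\psi$ nor the notion of equilibrium sequence. All the estimates below are uniform in $T\in(0,\eps]$.

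\subsection{Decomposition of the energy}\label{s1}

For $g:\T\to[0,1]$ and $a\in\A$ let
\[
E_a(g)=-\sum_{xy}g(x)g(y)h_{xy,a}+\sum_xg(x)^2\big(p_FP_{x,a}-\mu n_{x,a}\big),
\]
and let $E_a(g)=0$ if $a\notin\A$. Thus $H^0=E_0(1)+E_1(1)+U\sum_xm_x$. If $\sum_ig_i^2=1$, then $\sum_ig_i(x)g_i(y)=1-\frac12\sum_i(\nabla_{xy}g_i)^2$, which gives the IMS formula
\begin{equation}\label{ims}
E_a(1)=\sum_iE_a(g_i)-\frac12\sum_{xy}\sum_i(\nabla_{xy}g_i)^2\,h_{xy,a}.
\end{equation}
We shall use the bounds $\|h_{xy,a}\|\le1$ and $\pm h_{xy,a}\le n_{x,a}+n_{y,a}$.

Misplaced particles can be removed at little cost.

\begin{lemma}\label{L:clean}
For every state $\varrho$ and $Z\subset\T$ there is a state $\widetilde\varrho$, with the same law of $w$ and the same restriction to $Z^c$, which has no misplaced particle in $Z$ and satisfies
\[
\av{H^0}_{\widetilde\varrho}\le\av{H^0}_\varrho-\frac U2\sum_{x\in Z}\av{m_x}_\varrho+C\eps|Z| .
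\]
\end{lemma}

\begin{proof}
For $x\in Z$ and $a\in\A$, write $m=m_{x,a}$ and consider the map
\[
\varrho\longmapsto(1-m)\varrho(1-m)+c_{x,a}m\varrho\,mc_{x,a}^* .
\]
It sends states to states with $\av m=0$. It preserves the law of $w$, the means of the other $m_{y,b}$, and the restriction to $\{x\}^c$. By the Cauchy--Schwarz inequality it moves $\varrho$ by at most $3\av m_\varrho^{1/2}$ in trace norm.

Apart from $Um$, the only terms of $H^0$ whose means change are $\mu n_{x,a}$ and the $2d$ hopping terms of species $a$ at $x$. So the energy increases by at most
\[
-U\av m_\varrho+C\av m_\varrho^{1/2}\le-\tfrac U2\av m_\varrho+C^2/(2U).
\]
We apply these maps successively for all $x\in Z$ and $a\in\A$.
\end{proof}

\subsection{Energy and Peierls condition}\label{s2}

Following \cite{DR1}, we call an edge $xy$ with $w_x\ne w_y$ a \emph{domino}. Let $\D(X)$ be the number of dominoes with both ends in $X$. The next proposition is a localised form of the main estimate of \cite{FLU}, for which we give a different proof.

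\begin{proposition}\label{P:peierls}
Let $a\in\A$ and $g:\T\to[0,1]$. Let $X$ be a set such that $g=1$ at all sites within distance $1$ of $X$. If the state $\varrho$ has no misplaced particle in $\supp g$, then
\[
\av{E_a(g)}_\varrho\ge\alpha\av{\D(X)}_\varrho-\frac CL|\supp g| .
\]
\end{proposition}

We need two lemmas. For $q\in[-\pi,\pi]^d$ let $\Gamma(q)=\int A_+(k+q)A_-(k)\,dk$. Integrating first over $k_1$, we note that
\begin{equation}\label{dos}
\int\one_{\{|A(k)|<s\}}\,dk\le C\sqrt s\qquad(s>0).
\end{equation}

\begin{lemma}\label{L:gamma}
We have $\Gamma(q)\ge c|q|^5$.
\end{lemma}

\begin{proof}
Let $\Sigma=\{A<0\}$. It is a superlevel set of the centred function $\sum_i\cos k_i$, and both $\Sigma$ and its complement have positive measure. By symmetry,
\[
\int_\Sigma e^{\mathrm ik_i}dk=\frac1d\int_\Sigma\sum_l\cos k_l\,dk\ge c,
\]
uniformly in $|\mu|\le\mu^*$. Hence the set of $k\in\Sigma$ with $k+q\notin\Sigma$ has measure
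\[
\frac12\int|\one_\Sigma(k)-\one_\Sigma(k+q)|\,dk\ge\frac12\max_i|1-e^{-\mathrm iq_i}|\int_\Sigma e^{\mathrm ik_i}dk\ge c_1|q| .
\]
Take $s=c_2|q|^2$ with $c_2$ small. By \eqref{dos}, on a subset of measure at least $c_1|q|/2$ we have $A(k)\le-s$ and $A(k+q)\ge s$. Thus $\Gamma(q)\ge c_1|q|s^2/2$.
\end{proof}

\begin{lemma}\label{L:onebody}
Let $\phi:\T\to[0,1]$, seen as a multiplication operator, and let $G$ be an operator on $\ell^2(\T)$ with $0\le G\le\phi$. Then
\[
\Tr AG+p_F\sum_x\phi(x)\ge c\sum_{xy}(\nabla_{xy}\Delta\phi)^2-\frac CL\sum_x\phi(x).
\]
\end{lemma}

\begin{proof}
The diagonal entries of $A_-$ are a Riemann sum for $p_F$, with error at most $C/L$. It is therefore enough to bound from below
\[
Y=\Tr AG+\Tr A_-\phi=\Tr A_+G+\Tr A_-(\phi-G).
\]
Both terms on the right are nonnegative; this is the Berezin--Li--Yau inequality, with its remainder written as in \cite{FLLS}. Since $\|A\|\le4d$ and both $G$ and $\phi-G$ lie between $0$ and $1$, the Hilbert--Schmidt norms satisfy
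\[
\|A_+^{1/2}GA_-^{1/2}\|_2^2\le4d\Tr A_+G,\qquad\|A_+^{1/2}(\phi-G)A_-^{1/2}\|_2^2\le4d\Tr A_-(\phi-G).
\]
Adding the two operators, and writing $\widehat\phi(q)=\sum_x\phi(x)e^{-\mathrm iq\cdot x}$, we get
\[
8d\,Y\ge\|A_+^{1/2}\phi A_-^{1/2}\|_2^2=L^{-d}\sum_q|\widehat\phi(q)|^2\;L^{-d}\sum_kA_+(k+q)A_-(k).
\]
The inner Riemann sum is at least $\Gamma(q)-C/L$. By Lemma \ref{L:gamma}, $\Gamma(q)\ge c\big(\sum_i(2-2\cos q_i)\big)^3$. Parseval's identity and $\phi^2\le\phi$ finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:peierls}]
The operator $E_a(g)$ commutes with all $w_x$, so we may condition on $w$. Let $G_w$ be the one-particle density matrix of species $a$ in the conditioned state, and let $P(x)=\one_{\{w_x=a\}}$. We have $0\le G_w\le1$, and $G_w(x,x)=0$ whenever $g(x)>0$ and $P(x)=0$. Hence
\[
0\le gG_wg=gPG_wPg\le g^2P .
\]
We apply Lemma \ref{L:onebody} to $G=gG_wg$ and $\phi=g^2P$. Its left side is the conditional mean of $E_a(g)$. Let $xy$ be a domino in $X$, with $P(x)=1$ and $P(y)=0$. Then $\Delta\phi(x)\le-1$ and $\Delta\phi(y)\ge1$, so that $(\nabla_{xy}\Delta\phi)^2\ge4$.
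\end{proof}

Lemma \ref{L:clean} with $Z=\T$ and Proposition \ref{P:peierls} with $g=1$ show that every state satisfies
\begin{equation}\label{global}
\av{H^0}\ge\alpha\av{\D(\T)}+\frac U2\sum_x\av{m_x}-C\eps L^d .
\end{equation}

\begin{lemma}\label{L:apriori}
We have $|\psi_L(\nu)-\max(\nu,0)|\le C\eps$. If $\F_\nu(\varrho)+L^d\psi_L(\nu)\le\eps L^d$, then each of the quantities
\[
|\av{H^0}_\varrho|,\qquad\av{\D(\T)}_\varrho,\qquad U\sum_x\av{m_x}_\varrho,\qquad\max(\nu,0)L^d-\nu\sum_x\av{w_x}_\varrho
\]
is at most $C\eps L^d$.
\end{lemma}

\begin{proof}
Take the state with $w\equiv\#$, with species $\#$ in the Fermi sea if $\#\in\A$, and with no other light particle. It has $|\av{H^0}|\le CL^{d-1}$, whence $\psi_L(\nu)\ge\max(\nu,0)-C\eps$. On the other hand every state satisfies
\[
\F_\nu\ge\av{H^0}-\nu\sum_x\av{w_x}-C\eps L^d .
\]
The last quantity in the statement is nonnegative, so all the claims follow from \eqref{global}.
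\end{proof}

\subsection{Contours}\label{s3}

Let $\zeta\in(0,1)$ and let $\ell\ge2r$ be a multiple of $8$. Both are fixed in Annex B. For $L\ge\ell^2$ we cut $\Z/L\Z$ into $M=\lfloor L/\ell\rfloor$ intervals of length $\ell$ or $\ell+1$. Products of these intervals are the \emph{tiles}, indexed by $(\Z/M\Z)^d$. Two tiles are adjacent if their indices are at distance $1$, and connectedness of sets of tiles refers to this relation. For a tile $B$, let $B^+$ be the box of the sites within distance $\ell/4$ of $B$.

\begin{definition}
A tile $B$ is \emph{good} if $\D(B^+)\le\zeta\ell^{d-1}$, and \emph{bad} otherwise. The \emph{spin} of a good tile is the most frequent value of $w$ in $B^+$. A \emph{contour} is a connected component of the set of bad tiles.
\end{definition}

By the isoperimetric inequality (A4) of Annex A, the number of sites of $B^+$ at which $w$ differs from the spin of a good tile $B$ is at most
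\begin{equation}\label{minority}
C\,\D(B^+)^{d/(d-1)}\le C\min\big\{\zeta^{d/(d-1)}\ell^d,\ \ell\,\D(B^+)\big\}.
\end{equation}
The boxes of two adjacent tiles share at least $(\ell/2)^d$ sites. We take $\zeta$ so small that, by \eqref{minority}, \emph{adjacent good tiles have the same spin}.

Fix $j\ge0$ and assume $M\ge10\cdot5^j$. A contour is \emph{$j$-small} if it fits in a cube of $5^j\times\dots\times5^j$ tiles. Its exterior is then the component of its complement that contains the outside of this cube. Its \emph{hull} is the complement of the exterior, and lies in the cube. The exterior tiles adjacent to the contour are good, and form a connected set by (A5). They have therefore a common spin, the \emph{type} of the contour.

Distinct contours are not adjacent. So any other contour either lies in the hull of a given small contour, and is then small too, or neither meets nor is adjacent to this hull. In particular two hulls are either nested, or disjoint and not adjacent.

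\begin{definition}
Let $\I_j$ be the set of the tiles of all contours which are not $j$-small. The \emph{label} of a tile outside $\I_j$ is the type of the $j$-small contour with the largest hull containing it. If no such hull exists, the tile is good and its label is its spin. The \emph{$j$-skeleton} of $w$ consists of $\I_j$ and the labels. We denote by $I$ the union of the tiles of $\I_j$, and by $\Lambda_\#$ the union of the tiles with label $\#$.
\end{definition}

\begin{lemma}\label{L:skeleton}
\begin{enumerate}
\item Adjacent tiles outside $\I_j$ have the same label.
\item A tile outside $\I_j$ and adjacent to it is good, and its label is its spin.
\item Let $j\ge1$. Let $Q\subset Q'$ be concentric cubes of tiles with sides $3$ and $5$. Suppose that the tiles outside $Q$ have the same status (bad, or good with a given spin) in two configurations $w$ and $w'$. If $\I_{j-1}(w)$ does not meet $Q'$, then $w$ and $w'$ have the same $j$-skeleton.
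\end{enumerate}
\end{lemma}

\begin{proof}
Consider a maximal hull of a $j$-small contour. A tile adjacent to it from outside is good, lies in no other such hull, and has the type of the contour as its spin. Together with the agreement of spins on adjacent good tiles, this gives the first claim. It also shows that no such hull is adjacent to $\I_j$, which gives the second.

For the third claim, note that $w$ and $w'$ have the same contours among those that avoid $Q'$. The contours of $w$ which meet $Q'$ are $(j-1)$-small, so they lie in the concentric cube of side $5+2(5^{j-1}-1)\le5^j$. Now take a tile outside $Q'$ in a contour of $w'$ that meets $Q'$. It is joined to $Q'$ by a path of bad tiles which avoids $Q$. Hence it belongs to a contour of $w$ that meets $Q'$, and lies in the same cube. This proves that $\I_j(w)=\I_j(w')$, and that this set avoids $Q'$.

If $\I_j\neq\emptyset$, each component of its complement contains a tile adjacent to $\I_j$. Such a tile is outside $Q$, so the labels agree by the first two claims. If $\I_j=\emptyset$, the label is constant. The label of a tile is determined by the status of the tiles within distance $5^j$ of it, and we conclude by looking at a tile far from $Q$.
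\end{proof}

\subsection{Reference states and boundary conditions}\label{s4}

Let $\eta\in(0,\frac14)$ and assume $\eps\le\eta^2$. The function $\psi_L'$ is continuous and nondecreasing, with limits $0$ and $1$ by Lemma \ref{L:apriori}. So there are $\nu_0\le\nu_1$, depending on $L$, such that
\[
\psi_L'(\nu_0)=\eta,\qquad\psi_L'(\nu_1)=1-\eta .
\]
Let $\sigma_\#$ be the Gibbs state at $\nu_\#$. It is translation invariant and $\av{P_{x,\#}}_{\sigma_\#}=1-\eta$. By convexity,
\begin{equation}\label{convex}
\psi_L(\nu_1)\le\psi_L(\nu_0)+(1-\eta)(\nu_1-\nu_0).
\end{equation}

\begin{lemma}\label{L:ref}
We have $|\nu_\#|+|\psi_L(\nu_\#)|\le C\eta$. If $1-\#\in\A$, then $\av{n_{x,1-\#}}_{\sigma_\#}\le C\eta$. If $\#\in\A$, the number
\[
u_\#=p_F+L^{-d}\Big\langle-\sum_{xy}h_{xy,\#}-\mu\sum_xn_{x,\#}\Big\rangle_{\sigma_\#}
\]
satisfies $|u_\#|\le C\eta$.
\end{lemma}

\begin{proof}
Lemma \ref{L:apriori} gives $\eta|\nu_\#|\le C\eps$, hence the first claim. The second follows from $n_{x,1-\#}\le m_{x,1-\#}+P_{x,1-\#}$. It implies $|\av{E_{1-\#}(1)}_{\sigma_\#}|\le C\eta L^d$. Using Lemma \ref{L:apriori} again we get $|\av{E_\#(1)}_{\sigma_\#}|\le C\eta L^d$. Finally $\av{E_\#(1)}_{\sigma_\#}=(u_\#-\eta p_F)L^d$.
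\end{proof}

The following proposition replaces the bound on contour weights of the PSZ theory. Nothing is assumed about the state $\varrho$ inside the regions $\Lambda_\#$, beyond the value of the skeleton. The proof is in Annex B.

\begin{proposition}\label{P:glue}
There are $\zeta,\ell$ and $\tau,\eta_0>0$, depending only on $d,r,\mu^*$, such that the following holds for $\eta\le\eta_0$, $\eps\le\eta^2$, $j\ge0$ and $L$ large. If the $j$-skeleton takes a single value in the state $\varrho$, then
\[
\F_{\nu_0}(\varrho)+L^d\psi_L(\nu_0)\ge\tau|\I_j|+(\nu_1-\nu_0)\sum_{x\in\Lambda_1}\big(\av{w_x}_\varrho-1+\eta\big).
\]
\end{proposition}

From now on $\zeta$ and $\ell$ are fixed, and $C'$ denotes constants which may depend on them, but not on $j$, $\eta$, $\eps$ or $L$.

\subsection{Truncation of the contours}\label{s5}

To apply Proposition \ref{P:glue} we must measure the skeleton, which does not commute with the perturbation. For each possible $j$-skeleton $s$, let $\Pi_s$ be the projection on the configurations $w$ having this skeleton. Given a state $\varrho$, put $\pi_s=\av{\Pi_s}_\varrho$, and $\varrho_s=\Pi_s\varrho\Pi_s/\pi_s$ when $\pi_s>0$. Let
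\[
\iota_j=M^{-d}\av{|\I_j|}_\varrho ,
\]
which is nonincreasing in $j$. The measurement costs only in proportion to the density of contours at the previous scale.

\begin{lemma}\label{L:measure}
For $j\ge1$ and every state $\varrho$,
\[
\sum_s\pi_s\F_{\nu}(\varrho_s)\le\F_{\nu}(\varrho)+C'\eps M^d\big(\iota_{j-1}+e^{-5^j}+M^{-d}\big).
\]
\end{lemma}

\begin{proof}
The operators $H^0$ and $w_x$ commute with every $\Pi_s$. Fix $x$, and let $Q\subset Q'$ be as in Lemma \ref{L:skeleton}, centred at the tile of $x$. Since $\ell/4+r\le\ell$, a change of $w$ on the support of $V_x$ can alter the status of a tile only in $Q$.

The operator $V_x-\sum_s\Pi_sV_x\Pi_s$ has norm at most $2\eps$. It only connects configurations which agree outside the support of $V_x$ and have different skeletons. By Lemma \ref{L:skeleton}, both then belong to the event $\mathcal B_x$ that $\I_{j-1}$ meets $Q'$. The operator is thus unchanged when multiplied on both sides by $\one_{\mathcal B_x}$, and its mean is at most $2\eps\av{\one_{\mathcal B_x}}_\varrho$ in absolute value. The sum over $x$ is at most $C'\eps M^d\iota_{j-1}$.

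By (A3), it remains to bound $T$ times the Shannon entropy $-\sum_s\pi_s\ln\pi_s$. A contour which is not $j$-small has more than $5^j$ tiles. There are at most $M^dC^n$ connected sets of $n$ tiles. Given $\I_j$, there are at most $2^{1+3^d|\I_j|}$ choices of labels, by Lemma \ref{L:skeleton}. Hence, for a large constant $C_0=C_0(d)$,
\[
\sum_se^{-C_0|\I_j(s)|}\le2\exp\Big(M^d\sum_{n>5^j}\big(2^{3^d}Ce^{-C_0}\big)^n\Big)\le2\exp\big(M^de^{-5^j}\big).
\]
Jensen's inequality gives
\[
-\sum_s\pi_s\ln\pi_s\le C_0M^d\iota_j+M^de^{-5^j}+\ln2 .
\]
We conclude with $\iota_j\le\iota_{j-1}$ and $T\le\eps$.
\end{proof}

Let $X_j$ be the number of sites which are not described correctly by the $j$-skeleton. These are the sites of $I$ and, for each $\#$, the sites $x\in\Lambda_\#$ with $w_x\ne\#$.

\begin{proposition}\label{P:trunc}
Let $\eta\le\eta_0$, and let $\eps$ be small enough in terms of $\eta$. Let $\varrho_L$ be translation invariant states, along a sequence $L\to\infty$, such that
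\[
\av{w_0}_{\varrho_L}\ge\eta,\qquad\F_{\nu_0}(\varrho_L)+L^d\psi_L(\nu_0)=o(L^d).
\]
Then, along this sequence, $\nu_1-\nu_0\to0$ and for every $j\ge0$
\begin{equation}\label{induction}
\limsup_L\iota_j\le\sqrt\eps\,10^{-dj},\qquad\limsup_LL^{-d}\av{X_j}\le\eta^2/5 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{L:apriori}, for large $L$ the mean density of dominoes is at most $C\eps$. So the mean proportion of bad tiles is at most $C'\eps$. In particular $\iota_0\le C'\eps\le\sqrt\eps$.

A site counted by $X_j$ is of one of three kinds. It lies in a bad tile; or it lies in a good tile and differs from its spin; or it lies in the hull of a contour which is $k$-small and not $(k-1)$-small, for some $1\le k\le j$. By \eqref{minority}, the first two kinds have mean density at most $C'\eps$. A contour of the third kind is contained in $\I_{k-1}$, and its hull has at most $5^{kd}$ tiles. Therefore
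\[
L^{-d}\av{X_j}\le C'\eps+C\sum_{k=1}^j5^{kd}\iota_{k-1}.
\]
If the first bound of \eqref{induction} holds for all indices below $j$, the upper limit of the right side is at most $C'\sqrt\eps$. For small $\eps$, the second bound then holds at $j$. This settles the case $j=0$.

Let $j\ge1$, and assume \eqref{induction} for smaller indices. In every configuration we have $|\Lambda_1|\ge\sum_xw_x-X_j$, and so
\[
\sum_{x\in\Lambda_1}(w_x-1+\eta)\ge\eta|\Lambda_1|-X_j\ge\eta\sum_xw_x-2X_j .
\]
For large $L$ the mean of the right side is at least $\eta^2L^d/2\ge\eta^2M^d/2$. We apply Proposition \ref{P:glue} to each $\varrho_s$, average with the weights $\pi_s$, and use Lemma \ref{L:measure}. This yields
\begin{equation}\label{step}
\tau\iota_j+\frac{\eta^2}2(\nu_1-\nu_0)\le C'\eps\big(\iota_{j-1}+e^{-5^j}\big)+o(1).
\end{equation}
Both terms on the left are nonnegative, and $e^{-5^j}\le C\,10^{-dj}$. Hence $\limsup\iota_j\le C'\eps\,10^{-dj}$. For $\eps$ small, independently of $j$, this closes the induction.

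Finally \eqref{step} gives $\limsup(\nu_1-\nu_0)\le C'\eta^{-2}10^{-dj}$ for every $j$.
\end{proof}

\subsection{Proof of Proposition \ref{P:main}}\label{s6}

We choose $\eta\le\min(\eta_0,\kappa/2)$ small in terms of $\kappa$, and then $\eps$ as in Proposition \ref{P:trunc}. That proposition applies to $\varrho_L=\sigma_0$, and shows that $\nu_1-\nu_0\to0$.

Let $\nu_c$ be a limit point of $\nu_0$. By Lemma \ref{L:ref}, $|\nu_c|\le C\eta\le\kappa$. Along a subsequence, we eventually have $\psi_L'(\nu)\le\eta$ for each $\nu<\nu_c$, and $\psi_L'(\nu)\ge1-\eta$ for each $\nu>\nu_c$. Passing to the limit in the difference quotients, we obtain
\[
\psi'(\nu_c-)\le\eta,\qquad\psi'(\nu_c+)\ge1-\eta .
\]
As $\kappa<\frac12$, a convex function has at most one point with the property of item 1. This proves item 1, and also that $\nu_0$ and $\nu_1$ converge to $\nu_c$.

It follows that the states $\sigma_\#$ form equilibrium sequences at $\nu_c$. By Lemma \ref{L:ref}, species $1-\#$, if present, has density at most $C\eta$ in $\sigma_\#$. For species $\#$, if present,
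\[
L^{-d}\sum_k|A(k)|\,\big|\av{\widehat n_\#(k)}-\one_{\{A(k)<0\}}\big|=u_\#+O(1/L)\le C\eta .
\]
We treat separately the momenta with $|A(k)|<\eta^{2/3}$, whose proportion is at most $C\eta^{1/3}$ for large $L$, by \eqref{dos}. The sum in item 2 is then at most $C\eta^{1/3}\le\kappa/2$.

For item 3, let $\varrho_L$ be an equilibrium sequence at $\nu$. By translation invariance,
\[
\av{|w_0-w_y|}\le2\min\big(\av{w_0},1-\av{w_0}\big).
\]
This is enough if $\nu\ne\nu_c$, since the limit points of $\av{w_0}$ are then at most $\eta$ or at least $1-\eta$. It is also enough along a subsequence where $\av{w_0}<\eta$.

In the remaining case $\nu=\nu_c$ and $\av{w_0}\ge\eta$. Since $\nu_0\to\nu_c$, Proposition \ref{P:trunc} applies. Fix a lattice path from $0$ to $y$ with $|y|_1$ steps. If its translate by $x$ avoids $I$, then $x$ and $x+y$ have the same label. If moreover neither of them is counted by $X_j$, then $w_x=w_{x+y}$. Averaging over $x$ we get
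\[
\av{|w_0-w_y|}\le2L^{-d}\av{X_j}+2^d(|y|_1+1)\,\iota_j .
\]
We let $L\to\infty$ and then $j\to\infty$. By \eqref{induction} the upper limit is at most $\eta^2\le\kappa$. \qed

\subsection{Proofs of the theorems}\label{s7}

Theorem \ref{T:hub} follows from items 1 and 2 of Proposition \ref{P:main}, with $\mu_f^c=p_F+\nu_c$.

For Theorem \ref{T:kondo}, reversing all spins maps the model \eqref{kondo} in the field $\nu$ to the model in the field $-\nu$. So $-\nu_c$ has the property of item 1 as well, and $\nu_c=0$ by uniqueness. Item 2 with $\#=1$ gives the result.

\begin{proof}[Proof of Theorem \ref{T:seg}]
For even $L$, the transformation
\[
c_x\mapsto(-1)^{\sum_ix_i}c_x^*,\qquad f_x\mapsto(-1)^{\sum_ix_i}f_x^*
\]
preserves $|w_0-w_y|$, and preserves the canonical Hamiltonian up to a constant. It replaces the densities by $1-\rho_c$ and $1-\rho_f$. We may therefore assume $\rho_c+\rho_f<1$.

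We use the equivalence of ensembles \cite{Ru}: the canonical free energy density $\varphi$ exists, it is a convex function of the two densities, and the pressure is its Legendre transform. Let $(\mu,\mu_f)$ be a subgradient of $\varphi$ at $(\rho_c,\rho_f)$. The canonical states are translation invariant and form an equilibrium sequence for these chemical potentials. By item 3 of Proposition \ref{P:main}, it suffices to prove that $|\mu|\le\mu^*$, for some $\mu^*<2d$ depending only on the densities.

The function $p_F$ is strictly convex on $[-2d,2d]$, and its derivative $\rho_F$ increases from $0$ to $1$. Define $\bar\mu\in(-2d,2d)$ by $(1-\rho_f)\rho_F(\bar\mu)=\rho_c$, and choose $\mu^*\in(|\bar\mu|,2d)$. The convex function
\[
\Xi(\lambda)=\sup_\rho\big(\lambda\rho-\varphi(\rho,\rho_f)\big)-\lambda\rho_c
\]
attains its minimum at $\lambda=\mu$. For $|\lambda|\le\mu^*$ we have
\[
\big|\Xi(\lambda)-(1-\rho_f)p_F(\lambda)+\lambda\rho_c\big|\le C\eps .
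\]
Indeed, the upper bound on $\Xi$ follows from \eqref{global} at the chemical potential $\lambda$. For the lower bound we fill a slab with the heavy particles and its complement with the Fermi sea.

The function $(1-\rho_f)p_F(\lambda)-\lambda\rho_c$ has a strict minimum at $\bar\mu$. Hence $\Xi(\bar\mu)<\Xi(\pm\mu^*)$ for small $\eps$, and $|\mu|\le\mu^*$ by convexity.
\end{proof}

\section{Annex A: Standard inequalities}

Two states on disjoint sets of sites have a well-defined graded product, denoted by $\otimes$, because they are even \cite{AM}. The usual entropy inequalities, including strong subadditivity \cite{LR}, hold for even states. To see this, order the sites so that the disjoint sets involved are consecutive intervals. The Jordan--Wigner transformation then identifies the restrictions with partial traces. The Hilbert space of one site has dimension at most $8$. We use the following facts.

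\begin{itemize}
\item[(A1)] For disjoint $X$ and $Y$,
\[
S(\varrho|_X)-|Y|\ln8\le S(\varrho|_{X\cup Y})\le S(\varrho|_X)+S(\varrho|_Y),
\]
with equality on the right for a product state.

\item[(A2)] If $\sigma$ is translation invariant, then $S(\sigma|_X)\ge|X|L^{-d}S(\sigma)$ for every $X\subset\T$.

This is Shearer's inequality. Order the sites and put $s_x=S(\sigma|_{\{y\le x\}})-S(\sigma|_{\{y<x\}})$, so that $\sum_xs_x=S(\sigma)$. Strong subadditivity gives $S(\sigma|_X)\ge\sum_{x\in X}s_x$. It remains to average over the translates of $X$.

\item[(A3)] For orthogonal projections $\Pi_s$ with sum $1$, in the notation of Section \ref{s5},
\[
S(\varrho)\le S\Big(\sum_s\Pi_s\varrho\Pi_s\Big)=\sum_s\pi_sS(\varrho_s)-\sum_s\pi_s\ln\pi_s .
\]

\item[(A4)] Let $B\subset\Z^d$ be a box whose sides differ by a factor at most $2$, and let $X\subset B$. If $n$ edges join $X$ to $B\setminus X$, then $\min(|X|,|B\setminus X|)\le Cn^{d/(d-1)}$.

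This is the relative isoperimetric inequality in a Euclidean box, applied to a union of unit cubes.

\item[(A5)] Let $d\ge2$, and call two points of $\Z^d$ adjacent when they are at distance $1$ in the supremum norm. Let $\gamma$ be a finite connected set. The points of the infinite component of $\Z^d\setminus\gamma$ which are adjacent to $\gamma$ form a connected set \cite{Tim}.
\end{itemize}

\section{Annex B: Proof of Proposition \ref{P:glue}}

We write $\I=\I_j$. If $\I=\emptyset$, then $\T=\Lambda_\#$ for one value of $\#$. The claim then follows from $\F_{\nu_\#}(\varrho)\ge-L^d\psi_L(\nu_\#)$ and \eqref{convex}. So we assume $\I\neq\emptyset$.

The idea is to cut $\varrho$ near $I$, and to complete its part in $\Lambda_\#$ by the reference state $\sigma_\#$. The resulting state cannot have a lower free energy than $\sigma_\#$. This bounds the free energy of each part from below, with an error that comes only from the cut.

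\paragraph{Step 1: choice of the cut.}
Let $\delta(x)$ be the distance from $x$ to $I$, and put
\[
Z=\{\delta\le\ell\},\qquad O_\#=\Lambda_\#\setminus Z .
\]
Then $|Z|\le C\ell^d|\I|$. By Lemma \ref{L:skeleton}, $\Lambda_0$ and $\Lambda_1$ are not adjacent. Moreover $Z\setminus I$ is covered by at most $3^d|\I|$ good tiles whose spin is their label.

Let $b$ be an integer with $1\le b\le\ell/8$. For an integer $R\in[\ell/2,3\ell/4)$, define the collar $\mathcal C=\{R\le\delta\le R+b+1\}\subset Z$. Let $N_R$ be the number of sites with $\delta(x)\in\{R,R+1\}$ at which $w_x$ differs from the label. Put
\[
\mathcal E=b^{-2}|\mathcal C|+\av{\D(\mathcal C)}_\varrho+\av{N_R}_\varrho .
\]
There are $\ell/4$ values of $R$. A given site or edge belongs to $\mathcal C$ for at most $b+2$ of them, and a site contributes to $N_R$ for at most two. By the definition of good tiles and \eqref{minority}, averaging over $R$ shows that some $R$ satisfies
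\begin{equation}\label{cut}
\mathcal E\le C\Big(\frac1b+\frac{\zeta b}\ell+\zeta^{d/(d-1)}\Big)\ell^{d-1}|\I| .
\end{equation}
We fix this $R$ and set
\[
K_\#=\Lambda_\#\cap\{\delta>R\},\qquad\theta(x)=\frac\pi2\min\Big(1,\frac{(\delta(x)-R)_+}b\Big),\qquad\chi_\#=\one_{\Lambda_\#}\sin\theta .
\]

\paragraph{Step 2: lower bound on the energy of $\varrho$.}
Let $\widetilde\varrho$ be given by Lemma \ref{L:clean} for the set $Z$. For $a\in\A$ we use the partition of unity
\[
\chi_a^2+\one_{K_{1-a}}+\xi_a^2=1,\qquad\xi_a\ge0 .
\]
It is smooth on the side where species $a$ lives, and sharp on the other side. The function $\xi_a$ is supported in $Z$ and equals $1$ on $\{\delta\le\ell/2\}$.

Consider the error term in \eqref{ims}. On the smooth side, only edges of $\mathcal C$ contribute, and each contributes at most $Cb^{-2}$. On the sharp side, only edges $xy$ leaving $K_{1-a}$ contribute. Their ends lie in $\Lambda_{1-a}$, at distances $R$ and $R+1$ from $I$. As $\widetilde\varrho$ has no misplaced particle there,
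\[
|\av{h_{xy,a}}_{\widetilde\varrho}|\le\av{n_{x,a}+n_{y,a}}_{\widetilde\varrho}\le\av{P_{x,a}+P_{y,a}}_\varrho .
\]
The sum over these edges is at most $C\av{N_R}_\varrho$. The total error is thus at most $C\mathcal E$.

Next we apply Proposition \ref{P:peierls} with $g=\xi_a$ and $X=\bigcup_{B\in\I}B^+$. Every tile of $\I$ is bad, and an edge lies in at most $3^d$ boxes $B^+$. So $\D(X)\ge3^{-d}\zeta\ell^{d-1}|\I|$. With the notation
\[
Y_\#=\Big\langle E_\#(\chi_\#)+E_{1-\#}(\one_{K_\#})+U\sum_{x\in K_\#}m_x\Big\rangle_{\widetilde\varrho},
\]
we obtain
\begin{equation}\label{lower}
\av{H^0}_\varrho\ge Y_0+Y_1+3^{-d}\alpha\zeta\ell^{d-1}|\I|-C\mathcal E-C\eps|Z| .
\end{equation}

\paragraph{Step 3: the glued states.}
Fix $\#$, and abbreviate $K=K_\#$, $\chi=\chi_\#$, $\bar\chi=\sqrt{1-\chi^2}$ and $\sigma=\sigma_\#$. Take two copies of the system in the state $\widetilde\varrho\otimes\sigma$. Operators of the second copy carry a prime.

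If $\#\in\A$, we apply at each $x\in K$ the even unitary which rotates the pair $(c_{x,\#},c'_{x,\#})$ by the angle $\frac\pi2-\theta(x)$ when $P_{x,\#}=1$, and does nothing when $P_{x,\#}=0$. It is the identity outside $Z$. If $\#\notin\A$ we do nothing. We then keep the first copy on $K$ and the second copy on $K^c$. This defines a state $\varrho^\#$ of a single system, with
\begin{equation}\label{product}
\varrho^\#|_{Z^c}=\varrho|_{O_\#}\otimes\sigma|_{O_{1-\#}} .
\end{equation}
We claim that
\begin{equation}\label{upper}
\av{H^0}_{\varrho^\#}\le Y_\#+\frac{|K^c|}{L^d}\av{H^0}_\sigma+C\mathcal E+C\eta|Z| .
\end{equation}
We check this for the three terms of $H^0$ in turn.

\emph{The interaction.} The rotations commute with the $m_x$ of the first copy. The mean of $U\sum_xm_x$ in $\varrho^\#$ is therefore exactly $U\sum_{x\in K}\av{m_x}_{\widetilde\varrho}+U|K^c|\av{m_0}_\sigma$.

\emph{Species $1-\#$, if present.} It is not affected by the rotations. Its hopping terms between $K$ and $K^c$ have mean zero because the states are even. So the mean of $E_{1-\#}(1)$ is
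\[
\av{E_{1-\#}(\one_K)}_{\widetilde\varrho}+\av{E_{1-\#}(\one_{K^c})}_\sigma .
\]
By translation invariance, the second term differs from $|K^c|L^{-d}\av{E_{1-\#}(1)}_\sigma$ by half the sum of $\av{h_{xy,1-\#}}_\sigma$ over the edges leaving $K$. This is at most $C\eta|Z|$ in absolute value, by Lemma \ref{L:ref}.

\emph{Species $\#$, if present.} We drop the species index. For $x\in K$, the annihilation operator of the glued system corresponds to
\[
P_x\big(\chi(x)c_x+\bar\chi(x)c_x'\big)+(1-P_x)c_x=\chi(x)c_x+\bar\chi(x)P_xc_x'+(1-\chi(x))\,c_xm_{x,\#} .
\]
The last term annihilates the range of $\widetilde\varrho\otimes\sigma$, since $\chi(x)<1$ implies $x\in Z$. For $x\notin K$, the annihilation operator corresponds to $c_x'$.

Let $v_x=\bar\chi(x)P_x$ for $x\in K$, and $v_x=1$ otherwise. This is a function of the configuration $w$ of the first copy. Cross terms vanish because $\sigma$ is even, and hence
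\[
\av{c_x^*c_y}_{\varrho^\#}=\chi(x)\chi(y)\av{c_x^*c_y}_{\widetilde\varrho}+\av{v_xv_y}_{\varrho}\,\av{c_x^*c_y}_\sigma .
\]
We also have
\[
\sum_x\av{P_x}_{\varrho^\#}=\sum_x\av{\chi(x)^2P_x+v_x^2}_\varrho-\eta|K^c| .
\]
We write $2v_xv_y=v_x^2+v_y^2-(\nabla_{xy}v)^2$ and use the translation invariance of $\sigma$. This gives
\[
\av{E_\#(1)}_{\varrho^\#}=\av{E_\#(\chi)}_{\widetilde\varrho}+u_\#\sum_x\av{v_x^2}_\varrho-\eta p_F|K^c|+\frac12\sum_{xy}\av{h_{xy}}_\sigma\av{(\nabla_{xy}v)^2}_\varrho .
\]
The sum $\sum_xv_x^2$ lies between $|K^c|$ and $|K^c|+|Z|$. By Lemma \ref{L:ref}, the second and third terms together are at most $|K^c|L^{-d}\av{E_\#(1)}_\sigma+C\eta|Z|$.

In the last term only edges of $\mathcal C$ with at least one end in $K$ contribute. If both ends are in $K$, then
\[
(\nabla_{xy}v)^2\le Cb^{-2}+2\cdot\one_{\{w_x\ne w_y\}} .
\]
If $x\in K$ and $y\notin K$, then $\delta(x)=R+1$ and
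\[
(\nabla_{xy}v)^2\le Cb^{-2}+2(1-P_x).
\]
The last term is therefore at most $C\mathcal E$, and \eqref{upper} is proved.

\paragraph{Step 4: perturbation and entropy.}
Put
\[
\Phi_\#=\sum_{x\in O_\#}\av{V_x-\nu_\#w_x}_\varrho-TS(\varrho|_{O_\#}).
\]
Recall that $T$, $\|V_0\|$, $|\nu_\#|$ and $|\psi_L(\nu_\#)|$ are all at most $C\eta$. By (A1),
\begin{equation}\label{split}
\F_{\nu_0}(\varrho)\ge\av{H^0}_\varrho+\Phi_0+\Phi_1+(\nu_1-\nu_0)\sum_{x\in\Lambda_1}\av{w_x}_\varrho-C\eta|Z| .
\end{equation}

At most $C|Z|$ of the cubes $x+[-r,r]^d$ meet $Z$, and each of the others is contained in $O_0$ or in $O_1$. From \eqref{product}, (A1) and (A2) we get
\[
\F_{\nu_\#}(\varrho^\#)-\av{H^0}_{\varrho^\#}\le\Phi_\#+\frac{|O_{1-\#}|}{L^d}\Big(\F_{\nu_\#}(\sigma_\#)-\av{H^0}_{\sigma_\#}\Big)+C\eta|Z| .
\]
The sets $O_{1-\#}$, $K_\#^c$ and $\Lambda_\#^c$ differ only inside $Z$. Adding \eqref{upper}, and using $\F_{\nu_\#}(\sigma_\#)=-L^d\psi_L(\nu_\#)$, we find
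\[
\F_{\nu_\#}(\varrho^\#)\le Y_\#+\Phi_\#-|\Lambda_\#^c|\,\psi_L(\nu_\#)+C\mathcal E+C\eta|Z| .
\]
By the variational principle the left side is at least $-L^d\psi_L(\nu_\#)$. Therefore
\begin{equation}\label{piece}
Y_\#+\Phi_\#\ge-|\Lambda_\#|\,\psi_L(\nu_\#)-C\mathcal E-C\eta|Z| .
\end{equation}

\paragraph{Step 5: conclusion.}
We insert \eqref{lower} and \eqref{piece} in \eqref{split}. We then use \eqref{convex} to replace $\psi_L(\nu_1)$, together with $|\Lambda_0|+|\Lambda_1|=L^d-|I|$ and \eqref{cut}. The result is
\begin{multline*}
\F_{\nu_0}(\varrho)+L^d\psi_L(\nu_0)\ge(\nu_1-\nu_0)\sum_{x\in\Lambda_1}\big(\av{w_x}_\varrho-1+\eta\big)\\
+\Big[3^{-d}\alpha\zeta-C\Big(\zeta^{d/(d-1)}+\frac1b+\frac{\zeta b}\ell+\eta\ell\Big)\Big]\ell^{d-1}|\I| .
\end{multline*}
The constants $\alpha$ and $C$ depend only on $d,r,\mu^*$. We choose in turn $\zeta$ small, $b$ large, $\ell$ large and $\eta_0$ small, so that the bracket is at least $3^{-d}\alpha\zeta/2$ for all $\eta\le\eta_0$. The proposition follows with $\tau=3^{-d}\alpha\zeta\ell^{d-1}/2$. \qed

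\end{document}
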